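\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\VV}{\mathbb V}
\newcommand{\BB}{\mathbb B}
\newcommand{\WW}{\mathbb W}
\newcommand{\UU}{\mathbb U}
\newcommand{\GG}{\mathbf G}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\NS}{\operatorname{NS}_{\R}}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\ol}{\overline}

\title[Primitive groups with parabolic elements]
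{On the primitive automorphism groups of Calabi--Yau manifolds with parabolic elements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a projective Calabi--Yau manifold. We study subgroups $G\le\Aut(X)$ containing a zero entropy element of infinite order on cohomology. We show that either $G$ virtually preserves a rational fibration, or the action comes from an abelian variety, or $\dim X$ is even and $G$ is, up to finite groups, a group of isometries of a hyperbolic lattice, with the degree growth of the hyperk\"ahler case. Thus, outside the first two cases, every zero entropy subgroup is virtually abelian. The proof uses the recently established semiampleness of nef classes. Independently of that input, we obtain a Matsushita-type theorem for abelian fibrations on arbitrary projective manifolds with a primitive group of automorphisms.
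\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a complex projective manifold of dimension $n\ge 2$. An automorphism of $X$ has \emph{zero entropy} exactly when its eigenvalues on the real N\'eron--Severi space $\NS(X)$ are roots of unity. We call it \emph{parabolic} if, in addition, its action on $\NS(X)$ has infinite order.

Dinh, Lin, Oguiso and Zhang \cite{DLOZ1,DLOZ2} studied subgroups $Z\le\Aut(X)$ all of whose elements have zero entropy. Up to finite index and modulo $\Aut^0(X)$, such a group is unipotent. They conjectured that its nilpotency class $c_\ess(Z,X)$ is at most $n-1$, and asked which geometry is responsible for a large class.

Two models are known. On the $n$-th power of an elliptic curve, the class $n-1$ is attained. On a surface or a hyperk\"ahler manifold, the class is at most $1$, because the whole automorphism group acts on a hyperbolic lattice \cite{Og07}. A general Calabi--Yau manifold carries no evident quadratic form. The aim of this paper is to show that these two models are nevertheless the only indecomposable ones, and that one parabolic element is enough to force this structure on the whole group.

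\subsection{Primitive groups with parabolic elements}

Following Zhang \cite{Zh09} (see also \cite{Og14}), we call $G\le\Aut(X)$ \emph{primitive} if no finite index subgroup of $G$ preserves a dominant rational map $X\dashrightarrow B$ with $0<\dim B<n$.

Following Cantat and Zeghib \cite{CZ}, we call $(X,G)$ \emph{Kummer} if $X$ is birational to the quotient of an abelian variety $A$ by a finite group, in such a way that every element of a finite index subgroup of $G$ lifts to an automorphism of $A$.

A \emph{Q-torus} is the quotient of a complex torus by a finite group acting freely in codimension one. A smooth Q-torus is thus an \'etale quotient of a torus. A \emph{Q-abelian fibration} is a fibration whose general fiber is a smooth Q-torus.

We use the following case of the generalised abundance conjecture of Lazi\'c and Peternell \cite{LP}.

\begin{theorem}[OpenAI \cite{OAI}]\label{t:SA}
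Let $X$ be a projective manifold with $K_X$ pseudo-effective, and let $M$ be a nef $\Q$-divisor such that $K_X+M$ is nef. Then $K_X+M$ is numerically equivalent to a semiample $\Q$-divisor.
\end{theorem}

Here is our main result. We write $\deg_p(g)=(g^*H)^p\cdot H^{n-p}$ for a fixed very ample class $H$.

\begin{theorem}\label{t:main}
Let $X$ be a projective manifold of dimension $n\ge2$ with $K_X$ nef. Let $G\le\Aut(X)$ be a primitive subgroup containing a parabolic element. Then $K_X\equiv0$. If $(X,G)$ is not Kummer, then $n=2m$ is even, and the following assertions hold for a finite index subgroup $G'\le G$.
\begin{itemize}
\item[(1)] There are an integral lattice $\Lambda$ of signature $(1,k)$, $k\ge2$, and a homomorphism $G'\to \mathrm O(\Lambda)$ with finite kernel, whose image acts irreducibly on $\Lambda_\R$.
\item[(2)] For $0\le p\le n$ and $g\in G'$, we have
\[
\deg_p(g)\asymp \|g|_{\Lambda}\|^{\min(p,\,n-p)},
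\]
with constants independent of $g$.
\item[(3)] Every parabolic element of $G$ has a power preserving a Q-abelian fibration $X\to S$, where $S$ is a $\Q$-factorial klt Fano variety of dimension $m$ and Picard number one.
\end{itemize}
\end{theorem}

For zero entropy subgroups, the conjectural bound $n-1$ therefore drops to $1$.

\begin{corollary}\label{c:zero}
Let $X$ be a Calabi--Yau manifold of dimension $n\ge 2$ such that $\Aut(X)$ is primitive, and let $Z\le \Aut(X)$ be a zero entropy subgroup.
\begin{itemize}
\item[(1)] If $(X,\Aut(X))$ is not Kummer, then $Z$ is virtually abelian and its parabolic elements have quadratic growth on $\NS(X)$. If moreover $n$ is odd, then $Z$ is finite.
\item[(2)] If $c_\ess(Z,X)\ge2$, then $X$ is birational to a Q-torus.
\end{itemize}
\end{corollary}

Assertion (2) reaches the conclusion of \cite[Conjecture 1.8]{DLOZ2}. That conjecture assumes $c_\ess=n-1$ and $b_1(X)\neq0$. For Calabi--Yau manifolds with primitive automorphism group, class two already suffices, in every dimension and with no condition on $b_1$.

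The theorem also controls the elements of positive entropy. Let $d_p(g)$ denote the $p$-th dynamical degree.

\begin{corollary}\label{c:pos}
In the non-Kummer case of Theorem~\ref{t:main}, we have
\[
d_p(g)=d_1(g)^{\min(p,\,n-p)}\qquad(g\in G).
\]
For $g\in G'$, the number $d_1(g)$ is $1$, a quadratic unit or a Salem number. Every abelian subgroup of $G$ containing an element of positive entropy is virtually cyclic, and every subgroup of $G$ with property~$(T)$ is finite.
\end{corollary}

On surfaces, the hyperbolic lattice is given by the intersection form; see \cite{Gi,CD} for parabolic elements and the groups containing them. On hyperk\"ahler manifolds, it is given by the Beauville--Bogomolov--Fujiki form. There the formula for $d_p$ is due to Oguiso \cite{Og09}, the shape of the fibrations is due to Matsushita \cite{Ma}, and parabolic elements are studied in \cite{AV,AC}. For other manifolds of arbitrary dimension, the earlier classification results known to us require a very large group, such as a lattice of rank $n-1$ \cite{CZ} or an abelian group of dynamical rank $n-1$ \cite{Zh16}. Theorem~\ref{t:main} has no assumption on the rank, and the quadratic form is part of its conclusion.

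\subsection{Q-abelian fibrations}

One step of the proof is valid without any assumption on $K_X$.

\begin{theorem}\label{t:fib}
Let $X$ be a projective manifold of dimension $n\ge 2$, and let $G\le\Aut(X)$ be a primitive subgroup such that $(X,G)$ is not Kummer. Then every Q-abelian fibration $\pi:X\to S$ satisfies $\dim S\ge n/2$. If equality holds, then $S$ is a $\Q$-factorial klt Fano variety, and it is a finite image of an abelian variety.
\end{theorem}

The fibration is not assumed to be invariant, and $G$ need not contain a parabolic element.

Theorem~\ref{t:main} is proved in three steps. In \S\ref{s:fib} we prove Theorem~\ref{t:fib} by comparing the fibers of $\pi$ with their translates under $G$. In \S\ref{s:par} we obtain from a parabolic element a fibration with $\dim S\le n/2$, and we show that it is Q-abelian. The tool is an inequality between the second Chern class and Seshadri constants. The two bounds on $\dim S$ then meet, and in \S\ref{s:lat} we build the quadratic form and determine its signature.

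\begin{remark}
Theorem~\ref{t:SA} comes from a recent preprint. It is the only unpublished input of this paper, and it is applied only to $X$ itself. Theorem~\ref{t:fib} and Proposition~\ref{p:c2} do not depend on it.

Theorem~\ref{t:main} does not cover groups without parabolic elements, singular minimal models or uniruled manifolds. It does not assert that $X$ is hyperk\"ahler.
\end{remark}

\subsection{Terminology and Notation}

We work over $\C$. A \emph{Calabi--Yau manifold} is a projective manifold with $K_X\equiv0$. A \emph{fibration} is a surjective morphism $X\to S$ with connected fibers onto a normal projective variety with $0<\dim S<n$. For singularities we follow \cite{KM}.

The group $\Aut(X)$ acts on $\NS(X)$ on the left, by $gx=g_*x$. For a fibration $\pi$, we put $\pi_g=\pi\circ g^{-1}$. In terms of fields, $G$ is primitive if no finite index subgroup preserves a subfield of $\C(X)$ whose transcendence degree lies strictly between $0$ and $n$. Finite index subgroups of primitive groups are primitive.

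For an abelian variety $A$, we regard $H_1(A,\Q)$ as a subgroup of each tangent space of $A$. We shall use that the Stein factorization of any morphism from $A$ to a projective variety is the quotient by an abelian subvariety.

\section{Preliminary results}

\subsection{Nef classes}

The \emph{numerical dimension} $\nu(x)$ of a nef class $x$ is the largest $k$ with $x^k\cdot H^{n-k}>0$. If $x,y$ are nef and $y-x$ is pseudo-effective, then
\begin{equation}\label{e:mono}
x^k\cdot z_1\cdots z_{n-k}\le y^k\cdot z_1\cdots z_{n-k}
\end{equation}
for all nef classes $z_i$. In particular $\nu(x)\le\nu(y)$. Also, $\nu$ does not depend on $H$ and is invariant under $\Aut(X)$.

A class $x$ is \emph{semiample} if it is the class of a semiample $\Q$-divisor. It then defines a morphism $X\to S_x$ with connected fibers, which contracts exactly the $x$-trivial curves, and $\dim S_x=\nu(x)$. If $y$ is semiample and $cx-y$ is nef for some $c>0$, then $X\to S_y$ factors through $S_x$, so $y$ is pulled back from $S_x$. On a Calabi--Yau manifold, every rational nef class is semiample by Theorem~\ref{t:SA}.

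\subsection{Primitive groups}

\begin{lemma}\label{l:prim}
Let $G\le\Aut(X)$ be primitive.
\begin{itemize}
\item[(1)] Let $\pi:X\to S$ be a fibration. A rational function that is constant on the general fibers of $\pi_g$ for all $g\in G$ is constant.
\item[(2)] If $x\ne0$ is semiample, then some finite sum of $G$-translates of $x$ is big.
\end{itemize}
\end{lemma}

\begin{proof}
The field $\bigcap_g\pi_g^*\C(S)$ is $G$-invariant and has transcendence degree less than $n$. This gives (1).

For (2), choose a finite sum $y$ of translates of $x$ with $\nu(y)$ maximal. For $g\in G$, the fields $\C(S_y)$ and $\C(S_{gy})$ are algebraically closed in $\C(X)$. Both lie in $\C(S_{y+gy})$, which has the same transcendence degree by maximality. So they coincide, and $\C(S_y)$ is $G$-invariant. Since $\nu(y)>0$, primitivity gives $\nu(y)=n$.
\end{proof}

The next lemma is a variant of the standard Albanese argument; compare \cite{Zh09}.

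\begin{lemma}\label{l:alb}
Let $G\le\Aut(X)$ be primitive. Let $X'$ be a projective manifold such that $\C(X')/\C(X)$ is a finite Galois extension, and assume that every element of $G$ extends to an automorphism of $\C(X')$. If $b_1(X')\neq0$, then $(X,G)$ is Kummer.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the Galois group, and let $\widetilde G\supset\Gamma$ be the group of all extensions of elements of $G$. Let $a:X'\to A$ be the Albanese map. The function field of $a(X')$ is $\widetilde G$-invariant. Its $\Gamma$-invariants form a $G$-invariant subfield of $\C(X)$ of transcendence degree $\dim a(X')>0$. Hence $a$ is generically finite onto its image, and $\kappa(X')\ge0$.

The group $\widetilde G$ acts on the base of the Iitaka fibration through a finite group \cite[Theorem 14.10]{Ue}. If $\kappa(X')>0$, we obtain a non-constant $\widetilde G$-invariant function. It belongs to $\C(X)$, which contradicts primitivity. So $\kappa(X')=0$, and $a$ is surjective with connected fibers by Kawamata's theorem \cite{Ka}. Therefore $a$ is birational. Thus $X$ is birational to $A/\Gamma$, and $\widetilde G$ acts on $A$ by automorphisms.
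\end{proof}

\begin{remark}\label{r:aut0}
Let $X$ be a Calabi--Yau manifold. Then $\Aut^0(X)$ is an abelian variety, and it acts on the Albanese variety with finite kernel \cite{Fu}. Suppose that $G$ is primitive and $(X,G)$ is not Kummer. Lemma~\ref{l:alb} with $X'=X$ gives $\Aut^0(X)=1$. The stabilizer of an ample class in $\Aut(X)$ is then finite \cite{Fu,Li}.
\end{remark}

\subsection{Finite images of abelian varieties}

By a \emph{variation} on a variety we mean a polarizable variation of $\Q$-Hodge structures of type $\{(-1,0),(0,-1)\}$ on a smooth dense Zariski open subset. We identify two variations that agree on a smaller open subset. Concretely, a variation is the homology $H_1$ of a family of abelian varieties, viewed inside the bundle of Lie algebras.

Variations form a semisimple category \cite[4.2.6]{De}. A subvariation defined on a smaller open subset extends to the open subset on which the ambient variation is defined.

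The use of the ramification divisor in the next lemma follows \cite{HM}; see also \cite{Sh}.

\begin{lemma}\label{l:image}
Let $S$ be a normal projective variety of positive dimension which is the image of an abelian variety by a finite morphism.
\begin{itemize}
\item[(1)] $S$ is $\Q$-factorial and klt, and every nef and big class on $S$ is ample.
\item[(2)] Assume that $-K_S$ is not ample. Then there is a non-zero variation $\WW$ on an open subset $S_0\subset S$, with $\WW_s\subset T_sS$, having the following property. If $p:A\to S$ is any finite surjective morphism from an abelian variety, and $p$ is \'etale at $a\in p^{-1}(S_0)$, then
\[
\WW_{p(a)}\subset dp_a\bigl(H_1(A,\Q)\bigr).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $p:A\to S$ be finite and surjective, with ramification divisor $R$. Then $S$ is $\Q$-factorial by \cite[Lemma 5.16]{KM}. Since $K_A-R=p^*K_S$, it is klt by \cite[Proposition 5.20]{KM}. Nef and big classes on $A$ are ample, and ampleness descends under finite morphisms. This proves (1).

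Let $B\subset A$ be the identity component of the stabilizer of $R$, with $B=A$ if $R=0$. Then $R$ is the pullback of an effective ample divisor on $A/B$. Since $R\equiv-p^*K_S$ is not ample, $B\neq0$. If $p$ is \'etale at $a$, then $a+B$ is disjoint from $R$, and we set
\[
W(p,a)=dp_a\bigl(H_1(B,\Q)\bigr)\subset T_{p(a)}S .
\]

We claim that $W(p,a)$ depends only on $p(a)$. Let $p':A'\to S$, $a'$, $R'$, $B'$ be a second set of data with $p'(a')=p(a)$. Let $Y$ be the normalization of the component of $A\times_SA'$ through the smooth point $y=(a,a')$, with finite projections $f:Y\to A$ and $f':Y\to A'$. Let $E$ be the connected component of $f^{-1}(a+B)$ containing $y$.

The class $f'^*R'\equiv f^*R$ is trivial on $E$. So $f'(E)\subset a'+B'$, and $f'(E)$ does not meet $R'$. Outside $f'^{-1}(R')$, the map $f$ is \'etale in codimension one, by base change from $p'$. It is therefore \'etale there, by purity of the branch locus. Hence $E\to a+B$ is finite \'etale, and $E$ is an abelian variety with origin $y$. Now
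\[
df_y(H_1(E,\Q))=H_1(B,\Q),\qquad df'_y(H_1(E,\Q))\subset H_1(B',\Q).
\]
As $pf=p'f'$, we get $W(p,a)\subset W(p',a')$. The claim follows by symmetry.

Fix one morphism $p$, and let $S_0$ be the open set over which it is \'etale. By the claim, the constant variation $H_1(B,\Q)$ on $p^{-1}(S_0)$ descends to a variation $\WW$ on $S_0$, and $\WW$ has the required property.
\end{proof}

\section{Q-abelian fibrations and primitive groups}\label{s:fib}

In this section $X$ is an arbitrary projective manifold and $G\le\Aut(X)$ is primitive.

\subsection{The variation attached to a fibration}

Let $\pi:X\to S$ be a Q-abelian fibration. Choose a smooth open subset $S^\circ\subset S$ over which $\pi$ is smooth with Q-tori as fibers, and put $X^\circ=\pi^{-1}(S^\circ)$. For $x\in X^\circ$, let $F_x$ be the fiber through $x$. Choose an \'etale cover $e:(A,0)\to(F_x,x)$ by an abelian variety, and set
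\[
\VV_{\pi,x}=de_0\bigl(H_1(A,\Q)\bigr)\subset T_xF_x .
\]
This does not depend on $e$, since two such covers are dominated by a third.

Over a small ball in $S^\circ$, the cover $e$ extends to an \'etale cover by a smooth family of abelian varieties. Hence the spaces $\VV_{\pi,x}$ form a variation $\VV_\pi$ on $X^\circ$, polarized by $H$. Its Hodge structure is locally constant along the fibers of $\pi$. For $g\in G$, we have $\VV_{\pi_g}=g_*\VV_\pi$.

\begin{proposition}\label{p:inv}
Let $\BB\subset\VV_\pi$ be a non-zero subvariation. If $g_*\BB\cong\BB$ for all $g$ in a finite index subgroup of $G$, then $(X,G)$ is Kummer.
\end{proposition}

\begin{proof}
Replace $G$ by this subgroup. Choose an integral structure and a polarization on $\BB$. They give a map $\mu$ from $X^\circ$ to a moduli space of polarized abelian varieties, which is algebraic by \cite{Bo}.

Since $\BB\cong g_*\BB\subset\VV_{\pi_g}$, the map $\mu$ is constant on the general fibers of $\pi_g$, for every $g\in G$. By Lemma~\ref{l:prim}(1), it is constant. So the monodromy of $\BB$ lies in the automorphism group of a polarized abelian variety, and it is finite.

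Let $p:X'^\circ\to X^\circ$ be the Galois \'etale cover defined by the kernel of this monodromy, and let $X'$ be a smooth projective compactification of $X'^\circ$. The extension $\C(X')/\C(X)$ depends only on the isomorphism class of $\BB$. Hence every element of $G$ extends to $\C(X')$. By Lemma~\ref{l:alb}, it remains to show that $b_1(X')\ne0$.

The Stein factorization of $\pi\circ p$ is a smooth projective morphism $\pi':X'^\circ\to S'$ whose fibers are smooth Q-tori. Let $\mathbb H$ be the local system on $S'$ formed by the groups $H_1(F',\Q)$ of the fibers $F'$. Write such a fiber as $F'=A/\Delta$, with $\Delta$ finite and acting freely. The maps $H_1(A,\Q)\to H_1(F',\Q)$ define a morphism of local systems
\[
p^*\VV_\pi\longrightarrow\pi'^*\mathbb H .
\]
Along $F'$, the monodromy of $p^*\VV_\pi$ is the action of $\Delta$ on $H_1(A,\Q)$, and this morphism is the projection to the coinvariants. As $\Delta$ is finite, the morphism is injective on the invariants, and in particular on the constant local system $p^*\BB$.

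Thus $\mathbb H$ has a non-zero global section. A polarization identifies the local systems $\mathbb H$ and $R^1\pi'_*\Q$. By Deligne's theorem of the fixed part \cite[4.1.1]{De}, the map $H^1(X',\Q)\to H^0(S',R^1\pi'_*\Q)$ is surjective. Hence $b_1(X')\neq0$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:fib}}

Put $\VV=\VV_\pi$, and let $\BB_1,\dots,\BB_l$ be its simple constituents. Let $G_j\le G$ be the stabilizer of the isomorphism class of $\BB_j$. By Proposition~\ref{p:inv}, each $G_j$ has infinite index.

For a variation $\UU$, the set $\{g\in G: g_*\UU\cong\BB_j\}$ is empty or a coset of $G_j$. By Neumann's lemma \cite{Ne}, a group is not a finite union of cosets of subgroups of infinite index. We deduce:
\begin{itemize}
\item[$(*)$] For any simple variations $\UU_1,\dots,\UU_r$ on $X$, there is $g\in G$ such that none of the $g_*\UU_i$ is isomorphic to a subvariation of $\VV$.
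\end{itemize}

Let $g\in G$, and suppose that $(\pi,\pi_g):X\to S\times S$ is not generically finite. Its Stein factorization is a fibration $\psi$. Let $E$ be a general fiber of $\psi$, contained in a fiber $F$ of $\pi$, and let $e:A\to F$ be an \'etale cover by an abelian variety. The components of $e^{-1}(E)$ are connected components of fibers of $\pi_g\circ e$. So they are translates of an abelian subvariety of $A$, and they are \'etale over $E$.

Hence $\psi$ is Q-abelian and $\VV_\psi\subset\VV$. Symmetrically, $\VV_\psi\subset g_*\VV$. Therefore:
\begin{itemize}
\item[$(**)$] If $(\pi,\pi_g)$ is not generically finite, then some $g_*\BB_i$ is isomorphic to a subvariation of $\VV$.
\end{itemize}
By $(*)$ and $(**)$, the map $(\pi,\pi_g)$ is generically finite for some $g$. Thus $n\le2\dim S$.

Assume now that $n=2\dim S$. Let $g$ be any element such that $(\pi,\pi_g)$ is generically finite. For $x$ in a dense Zariski open subset of $X^\circ$, the map
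\begin{equation}\label{e:dpi}
d\pi_g:T_xF_x\longrightarrow T_{\pi_g(x)}S
\end{equation}
is an isomorphism. For a cover $e:(A,0)\to(F_x,x)$ as above, the morphism $\pi_g\circ e:A\to S$ is then \'etale at $0$. It is surjective, and it is finite because $A$ is an abelian variety. So Lemma~\ref{l:image} applies to $S$, and we only have to show that $-K_S$ is ample.

Suppose that it is not, and let $\WW$ be given by Lemma~\ref{l:image}(2). On a dense Zariski open set, the inverse of \eqref{e:dpi} maps $\WW_{\pi_g(x)}$ into $\VV_x$. This inverse is $\C$-linear and continuous in $x$. A continuous section of $\VV\otimes\R$ with values in $\VV$ is flat. Hence $\pi_g^*\WW=g_*\pi^*\WW$ is isomorphic to a subvariation of $\VV$.

Fix a simple constituent $\UU$ of $\pi^*\WW$. Together with $(**)$, we have shown that for \emph{every} $g\in G$, one of $g_*\UU,g_*\BB_1,\dots,g_*\BB_l$ is isomorphic to a subvariation of $\VV$. This contradicts $(*)$. \qed

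\section{The fibration attached to a parabolic element}\label{s:par}

\subsection{The second Chern class and curves of bounded degree}

For a Calabi--Yau manifold $F$ of dimension $d\ge2$ with an ample class $L$, Yau's theorem \cite{Ya} gives $c_2(F)\cdot L^{d-2}\ge0$, with equality if and only if $F$ is a smooth Q-torus. We need a quantitative complement. It combines a Bogomolov-type count of symmetric differentials with the following two results on Seshadri constants, valid for any projective manifold $F$ and ample line bundle $L$.

\begin{itemize}
\item[(S1)] Let $\alpha>0$. Suppose that $L^r\cdot Y\ge(r\alpha)^r$ for all irreducible subvarieties $Y$ of dimension $r\ge1$ not contained in a given proper closed subset. Then $\varepsilon(L,x)\ge\alpha$ at a very general point $x$ \cite[Theorem 3.1]{EKL}.
\item[(S2)] If $\varepsilon(L,x)>\sigma$ for an integer $\sigma$, then $L^{\otimes r}$ separates $\sigma r$-jets at $x$ for all large $r$ \cite[Theorem 5.1.17]{La}.
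\end{itemize}

For other recent uses of jets on Calabi--Yau varieties, see \cite{Xu}.

\begin{proposition}\label{p:c2}
Given $d\ge2$ and $\theta>0$, there is $M=M(d,\theta)$ with the following property. Let $F$ be a Calabi--Yau manifold of dimension $d$, and let $L$ be a very ample line bundle with
\[
c_2(F)\cdot L^{d-2}\ge\theta\, L^d .
\]
Then $F$ is covered by irreducible curves of $L$-degree at most $M$.
\end{proposition}

\begin{proof}
Let $t\ge3$ and $\sigma\ge1$ be integers, to be chosen in terms of $d$ and $\theta$, and put $M=(d(\sigma+1))^d$. The curves of degree at most $M$ sweep out a closed subset of $F$. Suppose that this subset is proper. Every positive-dimensional subvariety not contained in it has degree greater than $M$, as one sees by cutting with hyperplanes through a point. By (S1) and (S2), $L^{\otimes r}$ separates $\sigma r$-jets at a general point for all large $r$.

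Put $k=\sigma r$ and $a=tk$. The bundle of jets $J^k(L^{\otimes r})$ is generically generated by global sections. So it contains a trivial subsheaf of full rank $\binom{k+d}{d}$. It is filtered with quotients $\Sym^j\Omega_F\otimes L^{\otimes r}$ for $0\le j\le k$. Twisting by $L^{\otimes(a-r)}$, we obtain
\begin{equation}\label{e:jets}
\binom{k+d}{d}\,h^0\bigl(L^{\otimes(a-r)}\bigr)\le\sum_{j=0}^k h^0\bigl(\Sym^j\Omega_F\otimes L^{\otimes a}\bigr).
\end{equation}

Let $q:P\to F$ be the bundle of one-dimensional quotients of $\Omega_F$, with tautological class $\xi$. Then $K_P\equiv-d\xi$. The bundle $E=\Omega_F\otimes L^{\otimes2}$ is globally generated, because $L$ is very ample. For $r$ large and $j\le k$, we have $a>2(j+d)$, so $j\xi+aL-K_P$ is ample. By Kodaira vanishing, the terms on the right of \eqref{e:jets} are Euler characteristics.

Put $s_i=q_*(\xi^{d-1+i})$. By Riemann--Roch on $P$, the right side of \eqref{e:jets} equals
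\[
\sum_{i=0}^d\frac{k^{d+i}a^{d-i}}{(d+i)!\,(d-i)!}\;s_i\cdot L^{d-i}+O(k^{2d-1}).
\]
The left side equals $k^d(a-r)^dL^d/(d!)^2+O(k^{2d-1})$. Letting $r\to\infty$, we find
\begin{equation}\label{e:segre}
\Bigl(1-\frac1{t\sigma}\Bigr)^d\le\sum_{i=0}^d\frac{(d!)^2}{(d+i)!\,(d-i)!}\cdot\frac{s_i\cdot L^{d-i}}{L^d}\cdot\frac1{t^i}.
\end{equation}

Here $s_0=1$, $s_1\equiv0$ and $s_2\equiv-c_2(F)$. The factorial coefficient for $i=2$ is $\frac{d(d-1)}{(d+1)(d+2)}\ge\frac16$.

Since $E$ is nef, the degree against $L^{d-i}$ of any Chern monomial of $E$ of weight $i$ lies between $0$ and $c_1(E)^i\cdot L^{d-i}=(2d)^iL^d$ \cite[Corollary 2.6]{DPS}. The $s_i$ are universal polynomials in $L$ and the Chern classes of $E$. So $|s_i\cdot L^{d-i}|/L^d$ is bounded in terms of $d$ alone. Thus \eqref{e:segre} yields a constant $C=C(d)$ with
\[
1-\frac d{t\sigma}\le1-\frac{\theta}{6t^2}+\frac C{t^3}.
\]
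This is false if we choose $t\ge12C/\theta$ and then $\sigma>12dt/\theta$.
\end{proof}

\subsection{Rational limits of the group}

In the rest of this section, $X$ is a Calabi--Yau manifold and $G\le\Aut(X)$ is a primitive subgroup containing a parabolic element. Passing to a finite index subgroup, we assume that the Zariski closure $\GG$ of the image of $G$ in $\GL(\NS(X))$ is irreducible.

Let $\mathcal L$ be the set of non-zero endomorphisms $\Psi$ of $\NS(X)$ which are defined over $\Q$ and have the form
\[
\Psi=\lim_{k\to\infty}t_kh_k,\qquad t_k>0,\quad h_k\in G .
\]
This set contains the image of $G$, and a product of two of its elements is zero or lies in $\mathcal L$. Each $\Psi\in\mathcal L$ preserves the nef cone and the pseudo-effective cone. Since $H$ is interior to the nef cone, which contains no line, $\Psi H\neq0$. If $x$ is nef, then passing to the limit in the equalities $(h_kx)^{\nu(x)+1}\cdot H^{n-\nu(x)-1}=0$ gives
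\begin{equation}\label{e:nu}
\nu(\Psi x)\le\nu(x).
\end{equation}

Let $u\in G$ be parabolic. After replacing $u$ by a power, it is unipotent on $\NS(X)$. Let $N$ be its logarithm, let $j\ge1$ be maximal with $N^j\ne0$, and put $\Phi=N^j$. Then
\begin{equation}\label{e:Phi}
\Phi=\lim_{k\to\infty} j!\,k^{-j}u^k,\qquad (-1)^j\Phi=\lim_{k\to\infty} j!\,k^{-j}u^{-k}.
\end{equation}
Hence $\Phi\in\mathcal L$. Both limits preserve the nef cone, so $j$ is even. Finer information on such classes can be found in \cite{DLOZ1,HJ}; we need only the next observation.

\begin{lemma}\label{l:half}
We have $\nu(\Phi H)\le n/2$.
\end{lemma}

\begin{proof}
Let $e_p$ be the degree of the polynomial $k\mapsto(u^kH)^p\cdot H^{n-p}$. Then $e_p\le jp$, with equality for $p=\nu(\Phi H)$. The projection formula gives $e_p=e_{n-p}$. For this value of $p$, we conclude that $jp\le j(n-p)$.
\end{proof}

\begin{proposition}\label{p:flat}
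Choose $\Psi\in\mathcal L$ such that $\nu=\nu(\Psi H)$ is minimal. Then $1\le\nu\le n/2$, and the semiample class $\beta=\Psi H$ defines a Q-abelian fibration $\pi:X\to S$ with $\dim S=\nu$.
\end{proposition}

\begin{proof}
The bounds on $\nu$ follow from Lemma~\ref{l:half}. A general fiber $F$ of $\pi$ is a Calabi--Yau manifold of dimension $d=n-\nu$. If $d=1$, it is an elliptic curve, so assume $d\ge2$. For a nef class $x$ with $\nu(x)=\nu$, put
\[
\theta(x)=\frac{c_2(X)\cdot x^\nu\cdot H^{d-2}}{x^\nu\cdot H^d}.
\]
This function is continuous and invariant under scaling. For $h\in G$, the general fiber $hF$ of $\pi_h$ has trivial normal bundle. So $\theta(h\beta)$ is the ratio of $c_2(hF)\cdot H^{d-2}$ to the degree of $hF$. By Yau's theorem, it suffices to derive a contradiction from $\theta(\beta)>0$.

\smallskip
\emph{Step 1: many translates of $F$ have a large ratio.} Let
\[
G_1=\{g\in G:\Psi g\beta\ne0\}.
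\]
By Lemma~\ref{l:prim}(2), some sum $y$ of translates of $\beta$ is big. Then $\Psi y-\epsilon\beta$ is pseudo-effective for small $\epsilon>0$, so $\Psi y\ne0$. Thus $G_1$ is not empty. As it is cut out by a Zariski open condition, it is dense in $\GG$.

Let $g\in G_1$ and $\gamma=\Psi g\beta$. Since $\Psi g\Psi\in\mathcal L$, minimality and \eqref{e:nu} give $\nu(\gamma)=\nu$. The class $\gamma$ is semiample, and $c\beta-\gamma=\Psi(cH-g\beta)$ is nef for large $c$. So $\gamma$ is the pullback of a nef and big class on $S$. Consequently $\gamma^\nu$ is a positive multiple of $[F]$, and $\theta(\gamma)=\theta(\beta)$.

Write $\Psi=\lim t_kh_k$. Then $t_kh_kg\beta\to\gamma$. Hence there is an integer $k(g)$ with
\begin{equation}\label{e:large}
\theta(h_kg\beta)\ge\theta(\beta)/2\qquad\text{for all }k\ge k(g).
\end{equation}

\smallskip
\emph{Step 2: finitely many curve classes.} Let $M=M(d,\theta(\beta)/2)$ be as in Proposition~\ref{p:c2}. The irreducible curves on $X$ of degree at most $M$ have finitely many numerical classes. Let $\mathcal C$ be the set of those classes whose irreducible representatives have Zariski dense union in $X$. The curves in the remaining classes all lie in one proper closed subset.

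Let $h=h_kg$ be as in \eqref{e:large}. By Proposition~\ref{p:c2}, the general fibers of $\pi_h$ are covered by curves of degree at most $M$. So the image of $h$ belongs to the Zariski closed set
\[
\mathcal Z=\bigcup_{C\in\mathcal C}\{h\in\GG: h\beta\cdot C=0\}.
\]

\smallskip
\emph{Step 3: conclusion.} The Zariski closures in $\GG$ of the sets $\{h_k:k\ge l\}$ decrease with $l$, so they have a common point $h_\infty$. By Step 2, $h_\infty g\in\mathcal Z$ for every $g\in G_1$. Since $G_1$ is dense, $\mathcal Z=\GG$. Since $\GG$ is irreducible, a single class $C\in\mathcal C$ satisfies $h\beta\cdot C=0$ for all $h\in G$. Then $y\cdot C=0$. This is impossible, because $y$ is big and the curves of class $C$ are Zariski dense.
\end{proof}

\section{The hyperbolic lattice}\label{s:lat}

We keep the assumptions and notation of \S\ref{s:par}, and we assume that $(X,G)$ is not Kummer.

By Theorem~\ref{t:fib} and Proposition~\ref{p:flat}, the minimum of $\nu(\Psi H)$ over $\Psi\in\mathcal L$ is exactly $n/2$. So $n=2m$ is even. By Lemma~\ref{l:half}, the minimum is attained by $\Phi$, for any choice of the parabolic element $u$.

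From now on, $\beta=\Phi H$, and $\pi:X\to S$ is its fibration. It is Q-abelian, and it is preserved by $u$ because $u\beta=\beta$. By Theorem~\ref{t:fib}, $S$ is a $\Q$-factorial klt Fano variety of dimension $m$, and a finite image of an abelian variety.

\subsection{The Picard number of the base}

\begin{lemma}\label{l:rank1}
The variety $S$ has Picard number one. There is a rational linear form $\ell$ on $\NS(X)$, non-negative on the nef cone and positive on big classes, such that for all $w\in\NS(X)$,
\begin{equation}\label{e:fuj0}
\Phi w=\ell(w)\beta,\qquad \beta^m\cdot w^m=\kappa\,\ell(w)^m,
\end{equation}
where $\kappa=\beta^m\cdot H^m>0$.
\end{lemma}

\begin{proof}
We regard $\NS(S)$ as a subspace of $\NS(X)$. If $w$ is rational and nef, then $\Phi w$ is semiample and $c\beta-\Phi w$ is nef for large $c$. So the image of $\Phi$ lies in $\NS(S)$. By the cone theorem, the nef cone of $S$ is rational polyhedral. By Lemma~\ref{l:image}(1), a nef class $x\in\NS(S)$ lies on its boundary if and only if $\nu(x)<m$.

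Suppose that $\dim\NS(S)\ge2$, and let $x\neq0$ be a rational class on this boundary. For every $g\in G$, we have $\nu(\Phi gx)<m$ by \eqref{e:nu}. So $\Phi gx$ lies on one of the finitely many hyperplanes spanned by facets of the nef cone of $S$. Since $\GG$ is irreducible, one such hyperplane contains all the classes $\Phi gx$.

By Lemma~\ref{l:prim}(2), some sum $y$ of translates of $x$ is big. Then $\Phi y-\epsilon\beta$ is pseudo-effective for small $\epsilon>0$, so $\nu(\Phi y)\ge m$ by \eqref{e:mono}. Thus $\Phi y$ is ample on $S$ and lies on a supporting hyperplane of the nef cone, a contradiction.

Hence $\Phi w=\ell(w)\beta$ for a rational linear form $\ell$ with $\ell(H)=1$. It is non-negative on the pseudo-effective cone, and therefore positive on big classes. Finally,
\[
(u^kw)^m\cdot H^m=w^m\cdot(u^{-k}H)^m .
\]
Multiply by $(j!\,k^{-j})^m$ and let $k\to\infty$. By \eqref{e:Phi} and the evenness of $j$, we obtain the second identity in \eqref{e:fuj0}.
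\end{proof}

\subsection{The quadratic form}

Let $V\subset\NS(X)$ be the span of the orbit $G\beta$. For $x=g\beta$, put $b(x,w)=\ell(g^{-1}w)$. By \eqref{e:fuj0},
\begin{equation}\label{e:fuj}
x^m\cdot w^m=\kappa\,b(x,w)^m .
\end{equation}
Since $b(x,\cdot)$ is non-negative on the nef cone, \eqref{e:fuj} shows that it depends only on $x$, and that $b(x,y)=b(y,x)$ for $x,y\in G\beta$.

By this symmetry, a relation $\sum a_ix_i=0$ with $x_i\in G\beta$ implies that $\sum a_ib(x_i,\cdot)$ vanishes on $G\beta$, hence on $V$. So $b$ extends to a symmetric bilinear form on $V$, which is rational and $G$-invariant.

We have $b(\beta,\beta)=0$ because $\beta^{2m}=0$. As $V$ contains a big class, we can fix $y\in G\beta$ with $b(\beta,y)>0$. Let $\ol V$ be the quotient of $V$ by the radical of $b$. We denote images in $\ol V$ by a bar; note that $\bar\beta\ne0$.

\begin{proposition}\label{p:lorentz}
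The group $G$ acts irreducibly on $\ol V$. The form $b$ has signature $(1,k)$ on $\ol V$ for some $k\ge2$, and $j=2$.
\end{proposition}

\begin{proof}
Let $V'\subset V$ be a $G$-invariant subspace not contained in the radical. It contains an element $w$ with $\ell(w)=b(\beta,w)\ne0$. By \eqref{e:Phi}, it contains $\Phi w=\ell(w)\beta$. Hence $V'=V$, which proves irreducibility.

\smallskip
\emph{Step 1: the tangent space to the orbit.} Let $\fg$ be the Lie algebra of $\GG$, and put
\[
T=\R\beta+\fg\beta,\qquad \beta^\perp=\{w\in V:b(\beta,w)=0\}.
\]
Since $\fg$ acts by skew-symmetric maps, $T\subset\beta^\perp$. We claim that $b$ is negative definite on $\ol T/\R\bar\beta$.

By Zariski density, \eqref{e:fuj} holds for all $x\in\GG\beta$ and $w\in V$. Differentiating in $x$ at $\beta$, we get
\begin{equation}\label{e:diff}
\beta^{m-1}\cdot z\cdot w^m=\kappa\,b(\beta,w)^{m-1}b(z,w)\qquad(z\in T,\ w\in V).
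\end{equation}
Consider the symmetric form $Q(z,z')=\beta^{m-1}\cdot y^{m-1}\cdot z\cdot z'$ on $V$, and put $c_0=\kappa\,b(\beta,y)^{m-1}>0$. Differentiating \eqref{e:fuj} and \eqref{e:diff} in $w$ at $y$ gives
\begin{align}
Q(\beta,w)&=c_0\,b(\beta,w)&&(w\in V),\label{e:Q1}\\
m\,Q(z,z')&=c_0\,b(z,z')&&(z\in T,\ z'\in\beta^\perp).\label{e:Q2}
\end{align}

As $\beta$ and $y$ are nef, the Hodge index theorem shows that $Q$ has at most one positive eigenvalue. By \eqref{e:Q1}, the vector $\beta$ is $Q$-isotropic, is not in the kernel of $Q$, and has $Q$-orthogonal $\beta^\perp$. Therefore $Q$ is negative semi-definite on $\beta^\perp$. By \eqref{e:Q2}, $b(z,z)\le0$ for $z\in T$.

If $b(z,z)=0$, then $Q(z,z)=0$, so $Q(z,\cdot)$ vanishes on $\beta^\perp$. By \eqref{e:Q2} again, $b(z,\cdot)$ vanishes on $\beta^\perp$. This means that $\bar z\in\R\bar\beta$, and the claim is proved.

\smallskip
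\emph{Step 2: weights.} The image $\bar\fg$ of $\fg$ in $\mathfrak{so}(\ol V)$ acts irreducibly. So it is reductive, and its center consists of semisimple endomorphisms. The nilpotent endomorphism $\ol N\in\bar\fg$ therefore lies in $[\bar\fg,\bar\fg]$. By the Jacobson--Morozov theorem, it is the raising operator of an $\mathfrak{sl}_2$-triple in $\bar\fg$.

Let $\ol V=\bigoplus_i\ol V_i$ be the weight decomposition. We have $\ol N^{j+1}=0$ and $\ol N^j\ol V=\R\bar\beta$. So the highest weight is $j$, and $\ol V_j=\R\bar\beta$. The form $b$ pairs $\ol V_i$ with $\ol V_{-i}$, so vectors of non-zero weight are isotropic. The subspace $\ol T$ is graded, and Step 1 gives
\[
\ol T\subset\ol V_j\oplus\ol V_0 .
\]
The lowering operator sends $\bar\beta$ to a non-zero vector of $\ol T\cap\ol V_{j-2}$. Hence $j=2$ and $\ol V_0\ne0$.

Elements of $\bar\fg$ of non-negative weight preserve the line $\R\bar\beta$. By irreducibility and the Poincar\'e--Birkhoff--Witt theorem, $\ol V$ is spanned by $\bar\beta$ and by vectors $Y_1\cdots Y_r\bar\beta$, where $r\ge1$ and each $Y_i\in\bar\fg$ is homogeneous of negative weight. The vector $Y_r\bar\beta$ lies in $\ol T$ and has weight less than $2$, so it lies in $\ol V_0$. Thus $Y_1\cdots Y_r\bar\beta$ belongs to $\ol T\cap\ol V_0$ if $r=1$, and has negative weight if $r\ge2$.

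It follows that $\ol V_1=0$ and $\ol V_0\subset\ol T$. By duality, $\ol V_{-1}=0$. So $\ol V$ is the orthogonal sum of the hyperbolic plane $\ol V_2\oplus\ol V_{-2}$ and the non-zero negative definite space $\ol V_0$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main} and corollaries}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Theorem~\ref{t:SA} with $M=0$, the $G$-invariant class $K_X$ is semiample. If it were non-zero, it would be big by Lemma~\ref{l:prim}(2), and $\Aut(X)$ would be finite. Since $G$ contains a parabolic element, $K_X\equiv0$.

Assume that $(X,G)$ is not Kummer. Let $G'\le G$ be a finite index subgroup whose image in $\GL(\NS(X))$ has irreducible Zariski closure. We apply the results above to $G'$. We have seen that $n=2m$. Every parabolic element of $G$ has a unipotent power in $G'$. So (3) follows from the beginning of this section and Lemma~\ref{l:rank1}.

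Now fix one parabolic element, and let $\Lambda\subset\ol V$ be the image of the integral classes of $V$. Since $V$ and $b$ are rational, $\Lambda$ is a $G'$-invariant lattice on which a positive multiple of $b$ is integral. Proposition~\ref{p:lorentz} gives (1), except for the finiteness of the kernel.

Put $\alpha=\beta+y$. Since $\nu(\beta)=\nu(y)=m$, the identity \eqref{e:Q1} and its analogue for $y$ give
\[
\alpha^{n-1}\cdot w=\binom{n-1}{m}\bigl(\beta^m\cdot y^{m-1}+\beta^{m-1}\cdot y^m\bigr)\cdot w=c_1\,b(\alpha,w)\qquad(w\in V),
\]
with $c_1>0$. As $b(\alpha,\alpha)=2b(\beta,y)>0$, the nef class $\alpha$ is big. By \eqref{e:mono},
\[
\deg_p(g)\asymp D_p(g):=(g^{-1}\alpha)^p\cdot\alpha^{n-p}.
\]
Put $\lambda=b(g^{-1}\alpha,\alpha)$. Up to the constant factor $b(\alpha,\alpha)$, this is the hyperbolic cosine of the displacement of the point $[\bar\alpha]$ of hyperbolic space. So $\lambda\asymp\|g|_\Lambda\|$.

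We have $D_1(g)=D_{n-1}(g)=c_1\lambda$. By \eqref{e:fuj},
\[
D_m(g)\ge\kappa\sum_{x,x'\in\{\beta,y\}}b(g^{-1}x,x')^m\ge\kappa\,4^{-m}\lambda^m .
\]
The sequence $D_p(g)$ is log-concave in $p$ by the Khovanskii--Teissier inequalities, and $D_0(g)=D_n(g)=\alpha^n$. The values of $D_1$ and $D_{n-1}$ bound it from above by a constant times $\lambda^{\min(p,n-p)}$. The estimate for $D_m$ gives the same bound from below. This proves (2).

By (2), $\deg_1$ is bounded on the kernel of $G'\to\mathrm O(\Lambda)$. So this kernel moves $H$ within a bounded set of integral classes, which is finite. The kernel is finite by Remark~\ref{r:aut0}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:zero}]
Assume that $(X,\Aut(X))$ is not Kummer. If $Z$ has no parabolic element, its image in $\GL(\NS(X))$ is a torsion group of integral matrices, hence finite. Then $Z$ is finite by Remark~\ref{r:aut0}.

Otherwise, Theorem~\ref{t:main} applies to $G=\Aut(X)$, and $n$ is even. By Theorem~\ref{t:main}(2), all elements of $Z\cap G'$ have spectral radius one on $\Lambda$. Such a group of isometries of a hyperbolic lattice is virtually abelian of finite rank \cite[Theorem 2.1]{Og07}. The kernel is finite, so the same holds for $Z$. The growth is quadratic because $j=2$ in Proposition~\ref{p:lorentz}. This proves (1).

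If $c_\ess(Z,X)\ge2$, then $Z$ is not virtually abelian. By (1), $X$ is birational to a finite quotient $A/\Gamma$ of an abelian variety. If $A\to A/\Gamma$ were ramified along a divisor, then $-K_{A/\Gamma}$ would be numerically equivalent to a non-zero effective divisor, contrary to $\kappa(X)=0$. So $A/\Gamma$ is a Q-torus.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:pos}]
Apply Theorem~\ref{t:main}(2) to the powers of $g$ that lie in $G'$. This gives the formula for $d_p(g)$, and shows that $d_1(g)$ is the spectral radius of $g|_\Lambda$ when $g\in G'$. The spectral radius of an isometry of a hyperbolic lattice is $1$, a quadratic unit or a Salem number \cite{Mc}.

The group $G'$ acts properly on the real hyperbolic space of dimension $k$. An abelian subgroup containing an element of positive entropy preserves the axis of that element, so it is virtually cyclic. A group with property $(T)$ acting on a real hyperbolic space has a fixed point \cite{BHV}, so such a subgroup is finite. Both statements pass from $G'$ to $G$.
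\end{proof}

\end{document}
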